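\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\htau}{\hat\tau}
\newcommand{\degs}{\deg_{\mathrm{s}}}
\DeclareMathOperator{\rank}{rank}

\title{Self-scaled bounds with matrix coefficients,\\ and the nonnegative rank of pattern matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The self-scaled bound $\tau$ of Fawzi and Parrilo is the best lower bound on an atomic cone rank that a linear functional on the atoms can certify. We define a lower bound $\htau$ for the same ranks by allowing matrix coefficients in the decomposition. It is always at least $\tau$, and for the nonnegative rank it is also at least the plain rank. The improvement can be exponential. We give explicit matrices with $N$ rows for which $\tau$, the rank and the Boolean rank are polylogarithmic in $N$, while $\htau\geq N^{\Omega(1)}$.

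We then determine the nonnegative rank of pattern matrices up to a constant in the exponent. If $M_f$ is the composition of any nonnegative function $f$ of $k$ bits with an index gadget of size $m\geq\mathrm{poly}(k)$, then $\rank_+(M_f)=m^{\Theta(\deg_+f)}$, where $\deg_+$ is the conical junta degree. Earlier bounds of this kind apply to a positive shift of $f$, and we show that $\tau$ cannot remove the shift. Our proof rescales the factorization by a fixed point argument. As a consequence we obtain an exponential lower bound on monotone linear programs for an explicit function, which answers a question of Hrube\v{s} and of de Oliveira Oliveira and Pudl\'ak.
\end{abstract}

\section{Introduction}

\paragraph{Preliminaries} Let $K$ be a convex cone and $V$ an algebraic variety in a Euclidean space. The \emph{atomic rank} $\rank_{K,V}(A)$ of $A\in K$ is the least number of elements of $K\cap V$ that add up to $A$. Nonnegative matrices and the variety of matrices of rank at most one give the nonnegative rank $\rank_+$. The cp-rank and the nonnegative tensor rank are other examples. Every term in a decomposition of $A$ belongs to the set of \emph{atoms}
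\[ \cA_{K,V}(A)=\{R\in K\cap V \;:\; A-R\in K\}. \]
From this observation Fawzi and Parrilo \cite{FP} obtained the \emph{self-scaled bound}
\begin{equation}\label{eq:tau}
\rank_{K,V}(A)\;\geq\;\tau_{K,V}(A):=\sup\{L(A)\;:\;L\text{ linear},\ L\leq 1\text{ on }\cA_{K,V}(A)\}.
\end{equation}
For the nonnegative rank we replace the subscript $K,V$ by $+$.

\paragraph{Earlier work} The bound $\tau_+$ dominates the fractional rectangle cover number and the hyperplane separation bound \cite{FP}, the tool behind Rothvo{\ss}'s theorem on the matching polytope \cite{Rot}. Later work has mainly aimed to compute it. The semidefinite hierarchies of \cite{GLL,KLMS} converge to $\tau_+$, and so cannot exceed it, and \cite{BVG} evaluates it with nonconvex solvers. The recent lower bound for the spanning tree polytope already matches $\tau_+$ up to a constant \cite{PP}. Counting arguments give lower bounds of another kind, but for generic or random matrices \cite{FRT,Hru}. We know of no earlier explicit matrix, with entries of moderate bit size, whose nonnegative rank was shown to be exponentially larger than both $\tau_+$ and the rank.

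\paragraph{Matrix coefficients} Our first result strengthens \eqref{eq:tau} for every $K$ and $V$.

\begin{definition}
For $A\in K$, let $\htau_{K,V}(A)$ be the infimum of $s/\ell$ over all decompositions
\begin{equation}\label{eq:hat}
A\otimes I_\ell=\sum_{i=1}^s R_i\otimes p_ip_i^T,\qquad R_i\in K\cap V,\quad p_i\in\RR^\ell,\quad \|p_i\|_2=1.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:general}
For every $A\in K$ of finite atomic rank,
\[ \tau_{K,V}(A)\;\leq\;\htau_{K,V}(A)\;\leq\;\rank_{K,V}(A). \]
Moreover, let $\cL$ be a matrix-valued linear map, drawn at random from a finite set. If $\EE\rank\cL(R)\leq a$ for every atom $R$ of $A$, then $\EE\rank\cL(A)\leq a\,\htau_{K,V}(A)$. In particular $\htau_+(A)\geq\rank(A)$.
\end{theorem}

The definition is modelled on the fractional Haemers bound and the projective rank of a graph \cite{BC,MR}. The second statement is a self-scaled form of Razborov's rank measure \cite{Raz}.

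\paragraph{Pattern matrices} Let $X=[m]^k$ and $Y=\{\pm1\}^{k\times m}$. For $x\in X$ and $y\in Y$ put $y_x=(y_{1,x_1},\dots,y_{k,x_k})$. The \emph{pattern matrix} of $f:\{\pm1\}^k\to\RR$ is
\[ M_f(x,y)=f(y_x). \]
A \emph{conjunction} of width $t$ is the indicator function of a subcube of $\{\pm1\}^k$ obtained by fixing $t$ variables. For $f\geq0$ we use two degrees:
\begin{itemize}
\item $\deg_+f$ is the least $t$ such that $f$ is a nonnegative combination of conjunctions of width at most $t$.
\item $\degs f$ is the least $t$ such that $f$ is a real linear combination of conjunctions of width at most $t$ that vanish wherever $f$ does.
\end{itemize}

\begin{theorem}\label{thm:pattern}
Let $m\geq(2k)^{3000}$, and let $f:\{\pm1\}^k\to\RR_+$ be nonzero. Then:
\begin{enumerate}
\item $\htau_+(M_f)\geq\frac19\,m^{\lfloor(\degs f-1)/7\rfloor}$.
\item $m^{(\deg_+f)/60000}\leq\rank_+(M_f)\leq(km)^{\deg_+f}$.
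\end{enumerate}
\end{theorem}

We have not tried to optimize the constants. The closest earlier result is due to Kothari, Meka and Raghavendra \cite{KMR}. For an inner product gadget on $b\geq C\log k$ bits and $\EE f=1$, they prove the lower bound $2^{\Omega(b(\deg_+(f+1/k)-8\deg f))}$. Part 2 has no shift and no loss in $\deg f$, and it holds however small the obstruction to a low-degree representation of $f$ may be. The next theorem shows that neither part can be proved through $\tau_+$.

\begin{theorem}\label{thm:gap}
There are a constant $\delta>0$ and, for infinitely many $N$, explicit nonnegative rational matrices $A$ and $A'$ with $N$ rows and $2^{(\log N)^{O(1)}}$ columns, with the following properties.
\begin{enumerate}
\item For both matrices, $\tau_+$, the rank and the Boolean rank are at most $(\log N)^{O(1)}$.
\item $\htau_+(A')\geq N^\delta$.
\item $A$ is strictly positive and $\rank_+(A)\geq N^\delta$.
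\end{enumerate}
\end{theorem}

\paragraph{Monotone linear programs} A \emph{monotone linear program} for $\varphi:\{0,1\}^p\to\{0,1\}$ is a system of inequalities $Pu\leq c+Qa$, with $Q\geq0$ entrywise, that has a solution $u$ exactly when $\varphi(a)=1$. Hrube\v{s} \cite[Open Problem 3]{Hru} and de Oliveira Oliveira and Pudl\'ak \cite[Open Problem 1]{OP} asked for an explicit function that needs superpolynomially many inequalities. This amounts to bounding $\rank_+(M-\epsilon J)$ for \emph{every} $\epsilon>0$, where $M$ is an explicit matrix of small nonnegative rank and $J$ is the all-ones matrix. See \cite{Part} for the status of the problem and for bounds when $\epsilon$ is not too small.

\begin{corollary}\label{cor:lp}
Let $\varphi$ be the monotone function whose $p$ input bits select a set of 3XOR equations, and which equals $1$ when the set is unsatisfiable. For infinitely many $p$, every monotone linear program for $\varphi$ has $2^{p^{\Omega(1)}}$ inequalities.
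\end{corollary}

\paragraph{Idea of the proofs} A dual certificate for $\deg_+f$ gives a linear functional that is negative at $M_f$ and approximately nonnegative on rank-one matrices. The error in this approximation is what forces a shift. We split the error in two. One part is proportional to the weight that the certificate puts on the relevant subcubes. The other part has low rank once it is multiplied entrywise by a parity matrix, and rank is insensitive to magnitudes. To use this splitting we need a large rectangle on which the dominant term of the factorization is not much smaller than its maximum. We obtain one by rescaling rows and columns, with a scaling given by Kakutani's theorem.

Several ingredients are known, and we reprove them in the form that we need. Lemmas \ref{lem:spread}--\ref{lem:positive} follow \cite{GLMWZ,GPW,KMR}. Lemma \ref{lem:label} is a variant of the triangle lemma of \cite{GGKS}. Low-rank masks for pattern matrices come from \cite{Raz,PR}. The new steps are the combination of positivity with rank, and the choice of scaling in Section \ref{sec:exact}.

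\paragraph{Organization} Section \ref{sec:hat} proves Theorem \ref{thm:general} and the basic properties of $\htau_+$. Sections \ref{sec:pattern} and \ref{sec:exact} prove the two parts of Theorem \ref{thm:pattern}. Section \ref{sec:examples} gives the examples behind Theorem \ref{thm:gap} and Corollary \ref{cor:lp}.

\paragraph{Notations} We write $\circ$ for the entrywise product, $\EE Z$ for the mean of the entries of a matrix $Z$, and $\|Z\|_\infty$ for their largest absolute value. ``Rank-one'' means of rank at most one. The indicator of a set $\Omega$ is $\one_\Omega$. Densities and expectations refer to the uniform measure unless stated otherwise. For $T\subseteq[k]$ we put $\chi_T(z)=\prod_{i\in T}z_i$. If $\phi=\sum_T\hat\phi(T)\chi_T$, then $\phi^{\leq t}$ is the part of this sum with $|T|\leq t$.

\section{The bound with matrix coefficients}\label{sec:hat}

\subsection{Comparison with $\tau$ and with the rank}

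\begin{proof}[Proof of Theorem \ref{thm:general}]
Taking $\ell=1$ gives $\htau_{K,V}\leq\rank_{K,V}$. Now consider any decomposition \eqref{eq:hat}. Evaluating the second tensor factor, as a quadratic form, at $p_j$ gives
\[ A=R_j+\sum_{i\neq j}(p_i^Tp_j)^2R_i . \]
Hence every $R_j$ is an atom of $A$. Taking the trace of the second factor gives $\ell A=\sum_iR_i$. So $L(A)\leq s/\ell$ for every $L$ that is feasible in \eqref{eq:tau}.

Finally, $\cL(A)\otimes I_\ell=\sum_i\cL(R_i)\otimes p_ip_i^T$, so that $\ell\rank\cL(A)\leq\sum_i\rank\cL(R_i)$. Take expectations. The identity map gives $\htau_+(A)\geq\rank(A)$.
\end{proof}

\subsection{Properties}

The new bound keeps the structural properties proved for $\tau_+$ in \cite{FP}.

\begin{proposition}
For nonnegative matrices of compatible sizes,
\[ \htau_+(PAQ)\leq\htau_+(A),\qquad \htau_+(A+B)\leq\htau_+(A)+\htau_+(B),\qquad \htau_+(A\oplus B)=\htau_+(A)+\htau_+(B). \]
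In particular, $\htau_+$ is invariant under permutations and positive diagonal scalings, and does not increase on submatrices.
\end{proposition}
\begin{proof}
For the first inequality, replace each $R_i$ in \eqref{eq:hat} by $PR_iQ$. Tensoring \eqref{eq:hat} with an identity matrix preserves $s/\ell$. So decompositions of $A$ and $B$ can be given the same $\ell$ and then added. This proves subadditivity, and the upper bound for $A\oplus B$. Conversely, each $R_i$ in a decomposition of $A\oplus B$ is an atom, and so is supported in one block. The decomposition therefore splits into one for $A$ and one for $B$.
\end{proof}

\section{Pattern matrices}\label{sec:pattern}

\subsection{Definitions}

From now on $m\geq(2k)^{3000}$ and $N=|X|=m^k$. A \emph{partial assignment} is a pair $\rho=(I,\beta)$ with $I\subseteq[k]$ and $\beta\in\{\pm1\}^I$. Its width is $|\rho|=|I|$, and $C_\rho$ is the corresponding conjunction. We write $\phi_\rho$ for the function on $\{\pm1\}^k$ obtained from $\phi$ by substituting $z_I=\beta$. Its Fourier coefficients vanish on sets that meet $I$, and
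\begin{equation}\label{eq:restrict}
\widehat{\phi_\rho}(T)=2^{|I|}\,\EE[\phi\,C_\rho\chi_T]\qquad(T\cap I=\emptyset).
\end{equation}
For $\alpha\in[m]^I$, the rectangle
\[ \{x\;:\;x_I=\alpha\}\times\{y\;:\;y_{i,\alpha_i}=\beta_i\text{ for all }i\in I\} \]
is a \emph{cell} with assignment $\rho$. On this cell $M_\phi=M_{\phi_\rho}$. For an integer $d\geq1$, there are at most $(2km+1)^{2d}\leq m^{3d}$ cells of width at most $2d$. We will also use
\begin{equation}\label{eq:numbers}
2^{2d}(k+1)^{300d}\leq m^{d/9},\qquad 2(k/m)^{300d+1}\leq m^{-299d}.
\end{equation}

\subsection{Spread rectangles}

A nonempty set $F\subseteq X$ is \emph{spread off $I$} if $x_I$ is constant on $F$ and $\Pr_{x\in F}[x_T=\gamma]\leq m^{-|T|/2}$ for all $T\subseteq[k]\setminus I$ and $\gamma\in[m]^T$.

\begin{lemma}\label{lem:spread}
Every $F\subseteq X$ of density at least $m^{-t}$ contains a set of density at least $m^{-2t}$ that is spread off some $I$ with $|I|\leq2t$.
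\end{lemma}
\begin{proof}
Take a maximal $I$ such that $\Pr_{x\in F}[x_I=\alpha]\geq m^{-|I|/2}$ for some $\alpha$. By maximality, $\{x\in F:x_I=\alpha\}$ is spread off $I$. Its density lies between $m^{-t-|I|/2}$ and $m^{-|I|}$, which gives both bounds.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $F'$ contain at least half of a set $F\supseteq F'$ that is spread off $I$, and let $G\subseteq Y$ have density at least $m^{-k}$. Then for every integer $t\geq1$,
\[ \sum_{T\subseteq[k]\setminus I,\ |T|\geq t}\bigl|\EE_{(x,y)\in F'\times G}\,\chi_T(y_x)\bigr|\leq m^{-t/10}. \]
\end{lemma}
\begin{proof}
Fix a nonempty $T\subseteq[k]\setminus I$. The polynomial $h(y)=\EE_{x\in F'}\chi_T(y_x)$ has degree $|T|$, and
\[ \|h\|_2^2=\sum_\gamma\Pr_{x\in F'}[x_T=\gamma]^2\leq2m^{-|T|/2}. \]
The hypercontractive inequality \cite[Theorem 9.21]{OD} states that $\|h\|_p\leq(p-1)^{\deg h/2}\|h\|_2$ for $p\geq2$. Take $p=m^{1/4}\geq k\log_2m$. H\"older's inequality gives
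\[ |\EE_{y\in G}h(y)|\leq m^{k/p}\|h\|_p\leq2\sqrt2\,m^{-|T|/8}\leq m^{-|T|/9}. \]
The sum is therefore at most $\sum_{s\geq t}(km^{-1/9})^s\leq m^{-t/10}$.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $300d\leq k$, and suppose that $\EE[\nu C_\sigma]\geq0$ whenever $|\sigma|\leq300d$. Then every nonnegative rank-one matrix $R$ satisfies
\[ \EE[R\circ M_\nu]\geq-3m^{-15d}\|R\|_\infty\|\nu\|_\infty. \]
\end{lemma}
\begin{proof}
Assume $\|R\|_\infty=\|\nu\|_\infty=1$. Then $R$ is an average of indicators of rectangles, so we may take $R=\one_{F\times G}$. Using Lemma \ref{lem:spread}, remove from $F$ sets that are spread off some $I$ with $|I|\leq150d$, until the remainder has density below $m^{-75d}$. For each removed set, on which $x_I=\alpha$, split $G$ according to the bits $(y_{i,\alpha_i})_{i\in I}$. Discard the parts of $G$ of density below $m^{-300d}$. The remainder and the discarded rectangles have total density at most $2m^{-75d}$.

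Each retained rectangle lies in a cell, with some assignment $\rho$. By \eqref{eq:restrict} and the hypothesis, $|\widehat{\nu_\rho}(T)|\leq\widehat{\nu_\rho}(\emptyset)$ for $|T|\leq150d$. The other coefficients are at most $1$ in absolute value. By Lemma \ref{lem:fourier}, the mean of $M_\nu$ on the rectangle is at least $(1-m^{-1/10})\widehat{\nu_\rho}(\emptyset)-m^{-15d}\geq-m^{-15d}$.
\end{proof}

Fix $d\geq1$. A \emph{witness} with assignment $\rho=(I,\beta)$, $|I|\leq2d$, is a rectangle $F\times G$ in a cell with assignment $\rho$, such that $F$ is spread off $I$, $F$ has density at least $m^{-2d}$, and $G$ has density at least $m^{-4d}$. A \emph{labelling} attaches to every row $x$ a set $I(x)\subseteq[k]$ of size at most $2d$. It gives each entry the partial assignment
\[ \rho(x,y)=\bigl(I(x),(y_x)_{I(x)}\bigr). \]
Grouping the entries by $I(x)$, $x_{I(x)}$ and $\rho(x,y)$ partitions any rectangle into at most $m^{3d}$ rectangles. We call them \emph{pieces}. Each piece lies in a cell with assignment $\rho(x,y)$.

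\begin{lemma}\label{lem:label}
For every nonnegative rank-one matrix $R$ there are a labelling, and sets of \emph{bad} rows and \emph{bad} columns of density at most $m^{-d}$ each, with the following property. If neither $x$ nor $y$ is bad, then some witness $W$ with assignment $\rho(x,y)$ satisfies $\min_WR\geq R(x,y)$.
\end{lemma}
\begin{proof}
Write $R=uv^T$ with $u,v\geq0$. Call $x$ good if there is a set $F_x$ of density at least $m^{-2d}$, spread off some $I$ with $|I|\leq2d$, such that $x'_I=x_I$ and $u(x')\geq u(x)$ for all $x'\in F_x$. Label a good row by this $I$, and label the other rows, which are bad, by $\emptyset$. If the bad rows had density at least $m^{-d}$, they would contain a spread set as in Lemma \ref{lem:spread}. An element of that set with the least value of $u$ would be good, a contradiction.

For a cell of width at most $2d$ and a column $y$ of that cell, let $G_y$ be the set of columns $y'$ of the cell with $v(y')\geq v(y)$. Call $y$ bad if $G_y$ has density below $m^{-4d}$ for some cell. The columns made bad by one cell all lie in $G_y$, where $y$ is the one with the least value of $v$. So the bad columns have density at most $m^{3d}m^{-4d}$.

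For a good row $x$ and a good column $y$, take $W=F_x\times G_y$, using the cell that contains the piece of $(x,y)$.
\end{proof}

\subsection{Equality modulo low rank}

Let $H=M_{\chi_{[k]}}$, and write
\[ Z\equiv_qZ'\qquad\text{if}\qquad\rank\bigl((Z-Z')\circ H\bigr)\leq qN. \]
Such relations can be added or chained, and the values of $q$ then add. They are preserved when both sides are multiplied entrywise by a rank-one matrix, however large its entries. A uniformly random column $\eta$ of $H$ satisfies $\EE[\eta\eta^T]=I_N$. Hence, for every orthogonal projector $\Pi$ on $\RR^X$,
\begin{equation}\label{eq:isotropic}
\EE\|\Pi\eta\|_2^2=\rank\Pi.
\end{equation}

\begin{lemma}\label{lem:lowrank}
\begin{enumerate}
\item For every $\phi$ and every integer $t\geq0$ we have $M_\phi\equiv_qM_{\phi^{\leq t}}$ with $q=2(k/m)^{t+1}$.
\item If $Z\equiv_qZ'$, then $|\EE Z-\EE Z'|\leq\sqrt q\,\|Z-Z'\|_\infty$.
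\end{enumerate}
\end{lemma}
\begin{proof}
Row $x$ of $M_{\chi_T}\circ H$ depends only on $x_{[k]\setminus T}$, so this matrix has rank at most $Nm^{-|T|}$. Summing over $|T|>t$ proves part 1.

For part 2, let $\Pi$ project onto the column space of $(Z-Z')\circ H$. Then
\[ \EE(Z-Z')=\EE\bigl[((Z-Z')\circ H)\circ H\bigr]=\EE\bigl[((Z-Z')\circ H)\circ(\Pi H)\bigr]. \]
By \eqref{eq:isotropic}, the entries of $\Pi H$ have mean square at most $q$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The lower bound on $\htau_+$}

\begin{proof}[Proof of Theorem \ref{thm:pattern}, part 1]
Let $d=\lfloor(\degs f-1)/7\rfloor$. Since $\htau_+(M_f)\geq\rank(M_f)\geq1$, we may assume $d\geq1$. Note that $7d<\degs f\leq k$. By linear algebra there is a function $\mu$ with $\EE[\mu f]=1$ that is orthogonal to every conjunction of width at most $7d$ vanishing on the zeros of $f$. Let $\cL(Z)$ consist of $N$ independent uniformly random columns of $Z\circ M_\mu\circ H$.

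Let $R$ be an atom of $M_f$, and apply Lemma \ref{lem:label} to it. Partition the rectangle of good rows and columns into pieces. Consider a piece on which $R$ is not identically zero, with assignment $\rho=(I,\beta)$. Then $R$, and hence $M_f$, is positive on a witness $W$ with assignment $\rho$. For every $z$ with $z_I=\beta$, Lemma \ref{lem:fourier} gives
\[ \Pr_{(x,y)\in W}[y_x=z]=2^{|I|-k}\sum_{T\subseteq[k]\setminus I}\chi_T(z)\,\EE_W\chi_T(y_x)>0. \]
So $C_\rho$ vanishes on the zeros of $f$, and so does every conjunction that extends it. By \eqref{eq:restrict}, $(\mu_\rho)^{\leq5d}=0$. Lemma \ref{lem:lowrank} now shows that, on the good rows and columns, $R\circ M_\mu\circ H$ has rank at most $m^{3d}\cdot2(k/m)^{5d+1}N\leq m^{-d}N$. There are at most $m^{-d}N$ bad rows, and on average at most $m^{-d}N$ of the sampled columns are bad. Thus
\[ \EE\rank\cL(R)\leq3m^{-d}N. \]

On the other hand, $M_f\circ M_\mu=M_{f\mu}\equiv_{2k/m}J$. So $\cL(M_f)$ differs from $N$ random columns of $H$ by a matrix of rank at most $2kN/m$. A column of $H$ has squared norm $N$, so by \eqref{eq:isotropic} it lies in a given subspace of dimension $j$ with probability at most $j/N$. The $i$th sampled column therefore increases the rank with probability at least $1-(i-1)/N$. Hence $\EE\rank\cL(M_f)\geq N/2-2kN/m\geq N/3$. Theorem \ref{thm:general} gives $\htau_+(M_f)\geq m^d/9$.
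\end{proof}

\section{Nonnegative rank of pattern matrices}\label{sec:exact}

The preceding proof relies on the zeros of $f$. We now prove part 2 of Theorem \ref{thm:pattern}, where $f$ may be strictly positive. Fix a factorization into nonnegative rank-one matrices,
\[ M_f=R_1+\dots+R_r. \]
Let $\Delta=\deg_+f-1<k$, and assume for now that $\Delta\geq0$. By Farkas' lemma there is a function $\mu$ with $\EE[\mu f]<0$ such that $\EE[\mu h]\geq0$ for every $h\geq0$ that depends on at most $\Delta$ variables. Put
\[ w(\rho)=\EE[\mu C_\rho],\qquad \omega(t)=\max_{|T|\leq t}\bigl|\EE[\mu f\chi_T]\bigr|. \]
Then $w(\rho)\geq0$ for $|\rho|\leq\Delta$, and $\omega$ is positive and nondecreasing. Call an integer $d\geq1$ \emph{admissible} if
\[ r\leq m^{d/4}\qquad\text{and}\qquad302d\leq\Delta. \]
In Sections \ref{sec:tame} and \ref{sec:scaling} we fix an admissible $d$ and put $g=300d$.

\subsection{Tame terms}\label{sec:tame}

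\begin{definition}
A nonnegative rank-one matrix $R$ is \emph{$\theta$-tame} on a rectangle $\Omega$ if, for some labelling, $R(x,y)\,w(\rho(x,y))\leq\theta$ for all $(x,y)\in\Omega$.
\end{definition}

A tame matrix may be arbitrarily large where the weight $w$ vanishes. The next lemma shows that this is harmless modulo low rank.

\begin{lemma}\label{lem:tame}
Let $Z$ be a sum of at most $r+1$ nonnegative rank-one matrices that are $\theta$-tame on $\Omega$. Let $h$ depend on at most $\Delta-302d$ variables, with $|h|\leq1$. Then there is a matrix $\Psi$ such that
\[ \one_\Omega\circ Z\circ M_{\mu h}\equiv_{m^{-295d}}\Psi,\qquad\|\Psi\|_\infty\leq m^{d/2}\theta. \]
If $h\geq0$, then also $\EE\Psi\geq-m^{-11d}\theta$.
\end{lemma}
\begin{proof}
For each term, partition $\Omega$ into the pieces of its labelling. Let $R'$ be the restriction of the term to a piece with assignment $\rho$, and put $\nu=((\mu h)_\rho)^{\leq g}$. By Lemma \ref{lem:lowrank} and \eqref{eq:numbers},
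\[ R'\circ M_{\mu h}\equiv_{m^{-299d}}R'\circ M_\nu. \]
For $|T|\leq g$, the functions $C_\rho(1\pm h\chi_T)$ are nonnegative and depend on at most $\Delta$ variables. By \eqref{eq:restrict}, every coefficient of $\nu$ is therefore at most $2^{2d}w(\rho)$ in absolute value. So \eqref{eq:numbers} gives $\|R'\|_\infty\|\nu\|_\infty\leq m^{d/9}\theta$.

Suppose that $h\geq0$ and $|\sigma|\leq g$. Then $\EE[\nu C_\sigma]=\EE[(\mu h)_\rho C_\sigma]$. This is a positive multiple of $\EE[\mu hC_\rho C_{\sigma'}]\geq0$, where $\sigma'$ is the part of $\sigma$ on the variables that $\rho$ does not fix. Lemma \ref{lem:positive} gives $\EE[R'\circ M_\nu]\geq-3m^{-15d+d/9}\theta$.

Let $\Psi$ be the sum of all the matrices $R'\circ M_\nu$. There are at most $(r+1)m^{3d}\leq m^{3.3d}$ of them, and at most $r+1$ are nonzero at any one entry. The three claims follow.
\end{proof}

\subsection{Choosing the scaling}\label{sec:scaling}

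We want to play the largest witness against the errors in Lemma \ref{lem:tame}. The difficulty is that a witness for a term might lie entirely in the rows that Lemma \ref{lem:label} discards. The following lemma finds a scaling for which this does not happen.

\begin{lemma}\label{lem:fixed}
For every $\theta>0$, at least one of the following holds.
\begin{enumerate}
\item[(i)] All $R_j$ are $\theta$-tame on a rectangle $\Omega$ that omits at most a fraction $6m^{-3d/4}$ of the rows and of the columns.
\item[(ii)] There are a rank-one matrix $S$ with entries in $(0,1]$, a rectangle $\Omega$, and a witness $W$ with some assignment $\rho$, such that:
\begin{itemize}
\item all $S\circ R_j$ are $\theta$-tame on $\Omega$;
\item $w(\rho)\min_W(S\circ R_j)\geq\theta$ for some $j$;
\item $\Omega$ contains at least half of the rows and at least half of the columns of $W$.
\end{itemize}
\end{enumerate}
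\end{lemma}
\begin{proof}
Let $\cV$ be the disjoint union of $X$ and $Y$. Choose $L>0$ so large that $e^{-L}R_j(x,y)w(\rho)<\theta$ for all $j,x,y$ and all $|\rho|\leq2d$. For $\xi\in[0,L]^\cV$ put $S_\xi(x,y)=e^{-\xi_x-\xi_y}$.

Call $\xi$ \emph{heavy} if $w(\rho)\min_W(S_\xi\circ R_j)\geq\theta$ for some $j$ and some witness $W$ with assignment $\rho$. Call $E\subseteq\cV$ \emph{valid} at $\xi$ if it contains at most a fraction $m^{-3d/4}$ of $X$ and of $Y$, and all $S_\xi\circ R_j$ are $\theta$-tame on $(X\setminus E)\times(Y\setminus E)$. If $\xi$ is not heavy, then a valid set exists: apply Lemma \ref{lem:label} to the $r$ matrices $S_\xi\circ R_j$ and collect the bad rows and columns.

Let $\Phi(\xi)\subseteq[-1,1]^\cV$ be the convex hull of the vectors $\one_E-\frac15\one_\cV$ with $E$ valid at $\xi$, together with the vector $\one_\cV$ if $\xi$ is heavy. This set is nonempty and convex. There are finitely many possible generators, and each is present on a closed set of points $\xi$. So $\Phi$ has a closed graph.

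Kakutani's theorem \cite{Kak} states that a correspondence from a nonempty compact convex subset of a Euclidean space to itself, with closed graph and nonempty convex values, has a fixed point. Apply it on $[0,L]^\cV\times[-1,1]^\cV$ to
\[ (\xi,\zeta)\mapsto\{\mathrm{proj}(\xi+\zeta)\}\times\Phi(\xi), \]
where $\mathrm{proj}$ is the coordinatewise projection onto $[0,L]$. We obtain $\xi$ and $\zeta\in\Phi(\xi)$ such that
\[ \xi_v<L\;\Rightarrow\;\zeta_v\leq0,\qquad\qquad\xi_v>0\;\Rightarrow\;\zeta_v\geq0. \]
Let $\lambda$ be the coefficient of $\one_\cV$ in a convex combination that gives $\zeta$. If $\lambda=1$, then $\xi$ is heavy and all its coordinates equal $L$, which contradicts the choice of $L$. So $\lambda<1$, and there is a random valid set $E$ with
\[ \zeta_v=\lambda+(1-\lambda)\bigl(\Pr[v\in E]-\tfrac15\bigr)\qquad(v\in\cV). \]

Suppose that $\lambda=0$. Then $\Pr[v\in E]\geq1/5$ whenever $\xi_v>0$. So these $v$ form at most a fraction $5m^{-3d/4}$ of $X$ and of $Y$. Delete them, together with any one valid set. On the remaining rectangle $S_\xi=1$, so (i) holds.

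Suppose that $\lambda>0$. Then $\xi$ is heavy, with some witness $W$, and $\Pr[v\in E]\leq1/5$ whenever $\xi_v<L$. By the choice of $L$, the set $E$ stays valid when we remove from it all $v$ with $\xi_v=L$. After this change, $\Pr[v\in E]\leq1/5$ for every $v$. By Markov's inequality, $E$ contains more than half of the rows of $W$ with probability at most $2/5$, and likewise for the columns. Some outcome avoids both events, and this gives (ii).
\end{proof}

We can now bound every term of the factorization in terms of $f$. This plays the role that the inequality $R_j\leq M_f$ plays in \eqref{eq:tau}, but on the scale set by $\mu$.

\begin{proposition}\label{prop:self}
Alternative (i) of Lemma \ref{lem:fixed} holds with $\theta=m^{8d}\omega(g)$.
\end{proposition}
\begin{proof}
Multiply $f$ and the $R_j$ by a constant so that $\theta=1$, and suppose that (ii) holds. Write $W\cap\Omega=F'\times G'$ and $S\circ R_j=uv^T$ with $u,v\geq0$, where $j$ is as in (ii). Choose $a,b>0$ with $ab=1/w(\rho)$, $u\geq a\one_{F'}$ and $v\geq b\one_{G'}$. Put $R_0=\one_{F'\times G'}/w(\rho)$. Then
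\[ uv^T=R_0+(u-a\one_{F'})v^T+a\one_{F'}(v-b\one_{G'})^T. \]
The last two terms are nonnegative, rank-one and at most $uv^T$, so they are $1$-tame on $\Omega$. Hence
\begin{equation}\label{eq:split}
\one_\Omega\circ S\circ M_f=R_0+\one_\Omega\circ Z,
\end{equation}
where $Z$ is a sum of $r+1$ matrices that are $1$-tame on $\Omega$. Multiply \eqref{eq:split} entrywise by $M_\mu$, and replace each of the three terms as follows.
\begin{itemize}
\item By Lemma \ref{lem:lowrank}, the left side is $\equiv_{m^{-299d}}\Psi_f:=\one_\Omega\circ S\circ M_{(f\mu)^{\leq g}}$. Since $0<S\leq1$, we have $\|\Psi_f\|_\infty\leq(k+1)^g\omega(g)\leq m^{-7d}$.
\item Similarly, $R_0\circ M_\mu\equiv_{m^{-299d}}\Psi_0:=R_0\circ M_{(\mu_\rho)^{\leq g}}$. The constant coefficient of $(\mu_\rho)^{\leq g}$ is $2^{|\rho|}w(\rho)$, and the other coefficients are no larger in absolute value. So $\|\Psi_0\|_\infty\leq m^{d/9}$. The rectangle $F'\times G'$ has density at least $m^{-6d}/4$, so Lemma \ref{lem:fourier} gives $\EE\Psi_0\geq m^{-6d}/8$.
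\item Lemma \ref{lem:tame}, with $h=1$, replaces the last term by a matrix $\Psi$ with $\|\Psi\|_\infty\leq m^{d/2}$ and $\EE\Psi\geq-m^{-11d}$.
\end{itemize}
Thus $\Psi_0+\Psi\equiv_{m^{-294d}}\Psi_f$, and the two sides differ by at most $m^d$ in each entry. Part 2 of Lemma \ref{lem:lowrank} gives
\[ \tfrac18m^{-6d}-m^{-11d}-m^{-7d}\leq m^{-146d}, \]
which is false.
\end{proof}

\subsection{Proof of the characterization}

Proposition \ref{prop:self} has two consequences. The first limits the growth of $\omega$, and the second forces $\omega$ to grow.

\begin{lemma}\label{lem:growth}
If $d$ is admissible and $0\leq t\leq\Delta-302d$, then
\begin{align}
\omega(t)&\leq m^{9d}\,\omega(300d),\label{eq:cap}\\
\omega(t)&\leq2^{t+1}m^{-d/2}\,\omega(t+300d).\label{eq:grow}
\end{align}
\end{lemma}
\begin{proof}
Put $g=300d$. Take $\theta=m^{8d}\omega(g)$ and $\Omega$ from Proposition \ref{prop:self}. We apply Lemma \ref{lem:tame} to $Z=M_f$ with two choices of $h$.

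First let $h=\chi_T$ with $|T|\leq t$, and put $c=\EE[\mu f\chi_T]$. Part 1 of Lemma \ref{lem:lowrank} gives $M_{f\mu h}\equiv_{2k/m}cJ$. Hence $c\one_\Omega\equiv_{1/16}\Psi$, where $\|\Psi\|_\infty\leq b:=m^{d/2}\theta$. Since $\Omega$ has density at least $3/4$, part 2 of that lemma gives
\[ \tfrac34|c|-b\leq\tfrac14(|c|+b). \]
So $|c|\leq\frac52b\leq m^{9d}\omega(g)$, which proves \eqref{eq:cap}.

Next let $h=C_\sigma$ with $|\sigma|\leq t$, and put $\phi=(f\mu C_\sigma)^{\leq g}$. The conjunction $C_\sigma$ is an average of signed characters of degree at most $t$. So the coefficients of $\phi$ are at most $\omega(t+g)$ in absolute value, and $\|\phi\|_\infty\leq m^{d/9}\omega(t+g)$. We have $\one_\Omega\circ M_\phi\equiv_{m^{-294d}}\Psi$, where $\EE\Psi\geq-m^{-3d}\omega(g)$. These two matrices differ by at most $m^{9d}\omega(t+g)$ in each entry. The complement of $\Omega$ has density at most $12m^{-3d/4}$. Therefore
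\[ \EE[\mu fC_\sigma]=\EE M_\phi\geq-\bigl(m^{-3d}+m^{-138d}+12m^{-3d/4+d/9}\bigr)\omega(t+g)\geq-m^{-d/2}\omega(t+g). \]
Now fix $T$ with $|T|\leq t$. The at most $2^t$ numbers $\EE[\mu fC_{(T,\beta)}]$ add up to $\EE[\mu f]<0$. So the sum of their absolute values is at most twice the sum of their negative parts, which is at most $2^{t+1}m^{-d/2}\omega(t+g)$. This also bounds $|\EE[\mu f\chi_T]|$, and \eqref{eq:grow} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pattern}, part 2]
Write $f$ as a sum of nonnegative functions $f_I(z_I)$ with $|I|=\deg_+f$. Then
\[ M_f(x,y)=\sum_I\sum_{\alpha\in[m]^I}\one[x_I=\alpha]\;f_I\bigl((y_{i,\alpha_i})_{i\in I}\bigr), \]
which proves the upper bound.

The lower bound is trivial if $f$ is constant. Otherwise $\hat f(T)\neq0$ for some $T\neq\emptyset$. In row $x$ of $M_f$, the coefficient of the monomial $\prod_{i\in T}y_{i,\gamma_i}$ is $\hat f(T)\one[x_T=\gamma]$. So $\rank(M_f)\geq m$, which is enough when $\deg_+f\leq6602$.

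In the remaining case let $d=\lfloor\Delta/6602\rfloor\geq1$, and suppose that $r\leq m^{d/4}$. Then $d$ and $20d$ are both admissible. Apply \eqref{eq:grow} with parameter $20d$ and $t=300d$, and then \eqref{eq:cap} with parameter $d$ and $t=6300d$. This gives
\[ \omega(300d)\leq2^{300d+1}m^{-10d}\,\omega(6300d)\leq2^{300d+1}m^{-d}\,\omega(300d)<\omega(300d), \]
a contradiction. Hence $r>m^{d/4}$. Since $\deg_+f\leq6602(d+1)\leq13204d$, the lower bound follows.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Parity constraints on an expander}

Our examples count violated Tseitin constraints, as in \cite{GJW}. The dual certificate is the standard one \cite{Gri}, and we include its short construction.

Let $\Gamma$ be a simple cubic graph with $n$ vertices and $k=3n/2$ edges, in which every set $U$ of at most $n/2$ vertices has at least $\kappa|U|$ outgoing edges. Explicit infinite families with a fixed $\kappa>0$ exist \cite{HLW}. We take $n$ large and $m=(2k)^{3000}$. Choose signs $s_v$ with product $-1$, and impose the constraint $\prod_{e\ni v}z_e=s_v$ at every vertex $v$. Let $b_v(z)$ indicate that this constraint is violated, and let $B=\sum_vb_v$. The number $B(z)$ is always odd. For $0<\epsilon\leq1$ define the nonnegative functions
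\[ f_\epsilon=B-\epsilon,\qquad f'_\epsilon=(B-1)(B+\epsilon). \]

\begin{lemma}\label{lem:tseitin}
For every $0<\epsilon\leq1$, both $\deg_+f_\epsilon$ and $\degs f'_\epsilon$ are at least $\kappa n/2$.
\end{lemma}
\begin{proof}
Flipping the variables on a path changes $b_v$ exactly at its two ends. So for every $v$ there are assignments that violate only $v$. Let $P_v$ be the uniform distribution on them.

Let $I$ be a set of fewer than $\kappa n/2$ edges. After $I$ is deleted, some component $\Gamma_I$ has more than $n/2$ vertices. Otherwise, summing the expansion inequality over the components would give $2|I|\geq\kappa n$. Flipping a path inside $\Gamma_I$ shows that the law of $z_I$ under $P_v$ is the same for all $v\in\Gamma_I$. Also $\Gamma_I\subseteq\Gamma_T$ for $T\subseteq I$.

Define $\mu$ by $\hat\mu(T)=\EE_{P_v}\chi_T$ with $v\in\Gamma_T$ if $|T|<\kappa n/2$, and $\hat\mu(T)=0$ otherwise. Then
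\[ \EE[\mu h]=\EE_{P_v}h\qquad\text{whenever $h$ depends only on $z_I$, $|I|<\kappa n/2$ and $v\in\Gamma_I$.} \]
Thus $\mu$ is nonnegative on conjunctions of width below $\kappa n/2$. It is orthogonal to those that vanish on $\{B=1\}$, which is the zero set of $f'_\epsilon$. Deleting the edges at $u$ and $u'$ isolates these two vertices, so $\EE[\mu b_u]=\EE[\mu b_ub_{u'}]=0$. Hence $\EE[\mu f_\epsilon]=\EE[\mu f'_\epsilon]=-\epsilon$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take $\epsilon=1/N$, $A=M_{f_\epsilon}$ and $A'=M_{f'_\epsilon}$. They have $N=m^k$ rows and $2^{km}$ columns, and $n$, $k$ and $m$ are all $(\log N)^{O(1)}$. Parts 2 and 3 follow from Lemma \ref{lem:tseitin} and Theorem \ref{thm:pattern}.

For part 1, write
\[ A=(1-\epsilon)M_B+\epsilon M_{B-1},\qquad A'=M_{B(B-1)}+\epsilon M_{B-1}. \]
Each $b_v$ depends on three variables, and $B(B-1)=\sum_{u\neq v}b_ub_v$. So in both identities the first matrix has nonnegative rank at most $n^2m^6$, and its rank-one terms are atoms of the left side. It also has the same support as the left side, which bounds the Boolean ranks. Since $\rank(M_{B-1})\leq nm^3+1$, the ranks are bounded as well.

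Finally, $M_{B-1}$ is entrywise at most $A$ and at most $A'$. It is the sum of $N$ matrices with one nonzero row each, and these are atoms of both $A$ and $A'$. By \eqref{eq:tau},
\[ \tau_+(A),\ \tau_+(A')\;\leq\;n^2m^6+\epsilon N=n^2m^6+1. \qedhere\]
\end{proof}

\subsection{Monotone linear programs}

The encoding below is from \cite{GKRS}, and the passage from a linear program to a factorization is from \cite{Hru}.

\begin{proof}[Proof of Corollary \ref{cor:lp}]
Take one input bit for each of the $p=2\binom{km}{3}$ parity equations on three of the variables $y_{e,j}$. For a row $x$, let $a$ select the $n$ constraints of $\Gamma$, written in the variables $y_{e,x_e}$. Then $\varphi(a)=1$. For a column $y$, let $a'$ select all the equations that $y$ satisfies. Then $\varphi(a')=0$, and $\sum_ia_i(1-a'_i)=B(y_x)$.

Let $Pu\leq c+Qa$ be a monotone linear program for $\varphi$ with $s$ inequalities. For each $x$ choose a solution $u$, with slack $\sigma=c+Qa-Pu\geq0$. For each $y$, Farkas' lemma gives $\lambda\geq0$ with $\lambda^TP=0$ and $\lambda^T(c+Qa')<0$. Scale these vectors so that $\lambda^T(c+Qa')=-\epsilon$ for one common $\epsilon\in(0,1]$, small enough that all the vectors $\gamma=Q^T\lambda$ have entries in $[0,1]$. Then $\lambda^T\sigma=-\epsilon+\gamma^T(a-a')$, and so
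\[ B(y_x)-\epsilon=\lambda^T\sigma+\sum_i(1-\gamma_i)(1-a'_i)\,a_i+\sum_i\gamma_ia'_i\,(1-a_i). \]
This shows that $\rank_+(M_{f_\epsilon})\leq s+2p$. By Lemma \ref{lem:tseitin} and Theorem \ref{thm:pattern}, $s+2p\geq m^{\kappa n/120000}=2^{p^{\Omega(1)}}$.
\end{proof}

The same use of Theorem \ref{thm:pattern} is available for any unsatisfiable CNF. If $B$ counts its falsified clauses, then the least value of $\deg_+(B-\epsilon)$ over $\epsilon>0$ is its Sherali--Adams refutation degree \cite{FGGR}. So this degree determines $\min_{\epsilon>0}\rank_+(M_B-\epsilon J)$ up to a constant in the exponent.

\section{Summary and conclusion}

Matrix coefficients give a lower bound on every atomic cone rank that dominates the self-scaled bound. For the nonnegative rank it is exponentially stronger on explicit matrices. No such gap can occur for the cp-rank, because the self-scaled bound is then at least the rank \cite{FP}, and the cp-rank is at most quadratic in the rank. For pattern matrices, a scaling that depends on the factorization determines the nonnegative rank up to a constant in the exponent.

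Three questions remain open. First, we do not know whether $\htau_+$ itself is large on the strictly positive matrix of Theorem \ref{thm:gap}, since the argument of Section \ref{sec:exact} bounds $\rank_+$ directly. Second, we have no efficient algorithm for $\htau$, only the two kinds of certificate in Theorem \ref{thm:general}. Third, the constant $1/60000$ in Theorem \ref{thm:pattern} might be improvable to $1-o(1)$ as $\log m/\log k$ grows.

\end{document}
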